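\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{coro}[lem]{Corollary}
\newtheorem{propo}[lem]{Proposition}

\newcommand\eps\varepsilon
\newcommand\C{{\mathbb C}}
\newcommand\Q{{\mathbb Q}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\T{{\mathbb T}}
\newcommand\PP{{\mathcal P}}
\newcommand\h{{\mathrm h}}
\newcommand\tr{\operatorname{tr}}
\newcommand\vol{\widehat{\operatorname{vol}}}
\newcommand\la\langle
\newcommand\ra\rangle

\title{Sublinear heights on squares of modular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Assuming Brumer's conjecture, Parent bounded by $O(p^5\log p)$ the $j$-height of those quadratic points of $X_0(p)$ which do not come from $X_0^+(p)(\Q)$. We prove the bound $p^{3/4+\eps}$ unconditionally, and we prove it also for the points of $X_0^+(p)(\Q)$, with at most one exception. Since the exponent is less than $1$, all these points have integral $j$-invariant. For points of degree $d\le p^{1/2-\eps}$ without complex multiplication we obtain the bound $d^4p^{3/4+\eps}$, outside one isogeny class and its conjugates. The main tool is a repulsion principle for pairs of algebraic points, which holds newform by newform and needs no gap between the two heights.

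\medskip
Mathematics Subject Classification 11G18 (primary), 14G40, 14G05 (secondary).
\end{abstract}

\tableofcontents

\section{Introduction}

Let $p$ be a prime, $w$ the Fricke involution of $X_0(p)$, and $X_0^+(p)=X_0(p)/w$. Write $\h_j(P)$ for the absolute logarithmic Weil height of $j(P)$. Call a point \emph{non-special} if it is neither a cusp nor a CM point.

Using the winding quotient of $J_0(p)$, Parent \cite{Pa} proved under Brumer's conjecture that $\h_j(P)=O(p^5\log p)$ for all quadratic points $P$ other than the lifts of $X_0^+(p)(\Q)$. The restriction is inherent in the method. If the conjugate of $P$ is $wP$, the trace of $P$ is torsion in the winding quotient for trivial reasons, and nothing is learnt. The points left aside are the quadratic $\Q$-curves of degree $p$.

We start from the remark that the factors of rank one also impose a constraint, provided one looks at two points at once. If $L(f,s)$ has a simple zero at $s=1$, the $f$-component of $J_0(p)(\Q)\otimes\R$ is a line, so any two rational classes are parallel there. We shall show, on the other hand, that two non-isogenous points of height at least $p^{3/4+\eps}$ are nearly orthogonal in almost every $f$-component. This leads to the following results.

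\begin{theo}\label{main}
Let $\eps>0$ and let $p$ be large enough in terms of $\eps$. Every non-cuspidal point $P$ of degree at most $2$ on $X_0(p)$ satisfies
$$\h_j(P)\le p^{3/4+\eps},$$
except possibly the two lifts of a single point of $X_0^+(p)(\Q)$. On $X_0(p^2)$ the same bound holds with no exception.
\end{theo}

\begin{theo}\label{maind}
Let $\eps>0$, let $p$ be large enough in terms of $\eps$, and let $d\le p^{1/2-\eps}$. The non-special points of degree at most $d$ on $X_0(p)$ with
$$\h_j(P)>d^4p^{3/4+\eps}$$
all have even degree. Up to Galois conjugation, their elliptic curves lie in a single $\overline\Q$-isogeny class.
\end{theo}

An exponent below $1$ has a consequence which a general polynomial bound does not have. It gives potentially good reduction, which is the usual output of Mazur's formal immersion method. That method needs a quotient of rank zero, and the jacobian of $X_0^+(p)$ is expected to have none.

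\begin{coro}\label{integral}
For large $p$, at most one non-cuspidal point of $X_0^+(p)(\Q)$ has non-integral $j$-invariant. More generally, the elliptic curves with a rational $p$-isogeny over a number field of degree at most $p^{1/21}$ have potentially good reduction everywhere, apart from at most one $\overline\Q$-isogeny class and its conjugates.
\end{coro}

One expects that $X_0(p)$ has no non-special quadratic point at all for large $p$; for $\Q$-curves this is a conjecture of Elkies \cite{El}. We fall short of this in two ways. Our argument compares two points, so it leaves one exception. Moreover, the isogeny theorem \cite{GR} would dispose of the remaining points only if the exponent were below $1/2$.

Regarding earlier work, the rational points of $X_0^+(p^r)$ for $r\geq2$ are treated in \cite{BPR}. For $r=1$, Dogra and Le Fourn \cite{DL} used the factors of rank one, together with Chow--Heegner points, to prove that the quadratic Chabauty set is finite. Our repulsion principle (Theorem~\ref{repulsion}) descends from those of Mumford \cite{Mu} and Vojta \cite{Vo}. The explicit Vojta inequality of Yu, Yuan and Zhou \cite{YYZ}, valid for all curves, requires on $X_0(p)$ heights $\gg p^{17/3}\log p$ whose ratio is $\gg p^5$. Like these authors we use admissible metrics and Yuan's form of Siu's inequality.

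Very recently Turcas \cite{Tu} deduced uniform boundedness of isogenies from the Bombieri--Lang conjecture. He reports \cite[\S1.4]{Tu} an announcement by Alp\"oge, with proofs omitted, of that conjecture and of Serre's uniformity for $p>2^{2^{2^{20}}}d^4$. We have not seen these proofs, and nothing below depends on them. The announced uniformity bound would supersede our height bounds in degree $d\le cp^{1/4}$, the quadratic case included. It does not cover the rest of the range of Theorem~\ref{maind}, nor Theorem~\ref{repulsion}, which concerns points of arbitrary degree.

\medskip

The article is arranged as follows. Section~2 collects facts on Hecke correspondences. Section~3 compares heights and estimates the pairing of a point with its Hecke translates. Section~4 shows that Hecke curves are the only obstruction to the positivity of Vojta divisors on $X_0(p)^2$. Section~5 turns that positivity into a height inequality, and Section~6 derives the repulsion principle. The height bounds are proved in Section~7.

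\medskip

\noindent{\bf Convention.} We fix $0<\eta\le1/100$ and take $p$ large in terms of $\eta$. Implied constants may depend on $\eta$. We write $A\preceq B$ if $|A|\ll_\eps p^\eps B$ for every $\eps>0$. Heights, arithmetic intersection numbers and arithmetic volumes are divided by the degree of the base field.

\section{Curves, jacobians and Hecke correspondences}

\subsection{The jacobian}

Put $X=X_0(p)$ and $J=J_0(p)$. The genus is $g=p/12+O(1)$, and $f$ runs through the $g$ newforms of weight $2$ and level $p$. By Ribet \cite{Ri}, $\mathrm{End}(J_\C)\otimes\Q$ is the Hecke algebra $\T_\Q$. An element $T$ of $\T_\R$ is an arbitrary family of real eigenvalues $T_f$. We set
$$\tr T=\sum_fT_f,\qquad\|T\|^2=\frac1g\tr(T^2),\qquad\|T\|_\infty=\max_f|T_f|.$$

A point or divisor $D$ is identified with the class of $D-(\deg D)\infty$ in $J(\overline\Q)\otimes\R$. Both cusps then become zero. The N\'eron--Tate pairing $\la\cdot,\cdot\ra$ is normalized so that $|x|^2=\la x,x\ra$ is twice the $\Theta$-height. Hecke operators are self-adjoint, so the pairing is the sum of its $f$-components $\la\cdot,\cdot\ra_f$, with seminorms $|\cdot|_f$.

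For $r=0,1$, let $\mathcal F_r$ be the set of $f$ such that $L(f,s)$ has order $r$ at $s=1$. Forms in $\mathcal F_1$ have $w_f=1$. We use the following results of \cite{KMV} and of \cite{GZ,KL}:
\begin{equation}\label{ranks}
\#\mathcal F_r\gg g,\quad\text{and for }f\in\mathcal F_r\text{ the $f$-component of }J(\Q)\otimes\R\text{ has dimension }r.
\end{equation}

\subsection{Hecke curves}

For $p\nmid n$, let $C_n\subset X\times X$ be the correspondence of cyclic $n$-isogenies. Thus $C_1$ is the diagonal $\Delta$, and $T_n=\sum_{m^2|n}C_{n/m^2}$. A \emph{Hecke curve} is a curve $C=C_n$ or $C=wC_n$. We write $n(C)=n$, and $\psi(C)=n\prod_{\ell|n}(1+1/\ell)$ for its degree over either factor. The Ramanujan bound gives
\begin{equation}\label{ramanujan}
|C_f|\ll_\eps n(C)^{1/2+\eps},\qquad|C_f|\le\tfrac{2\sqrt2}{3}\,\psi(C)\quad\text{if }n(C)>1.
\end{equation}
If $P$ is non-special, the divisors $CP$ are reduced and pairwise disjoint. An isogeny of degree $n$ changes $\h_j$ by $O(\log2n)$, see \cite{Paz}. We put $\h_j=0$ at the cusps.

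\begin{lem}\label{fixed}
Let $C,C'$ be Hecke curves, $n=n(C)$ and $n'=n(C')$, with $4nn'<p^2$.
\begin{enumerate}
\item[(a)] If $C\ne\Delta$, the divisor $C\cap\Delta=\sum m_yy$ is supported on cusps and CM points. One has $m_y\preceq1$ at CM points, and $\sum m_y(1+\h_j(y))\preceq n+\sqrt{np}$.
\item[(b)] One has $\tr(CC')-\delta_{C,C'}\,g\,\psi(C)\preceq nn'+\sqrt{nn'p}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The cusps contribute $\ll\sum_{ab=n}\min(a,b)$. At any other point $(E,G)$, each branch of $C$ is transverse to $\Delta$ and comes from a non-scalar endomorphism $\alpha$ of $E$.

For $C=C_n$, the norm of $\alpha$ is $n$. Its trace takes $O(\sqrt n)$ values, and $G$ is one of at most two eigenlines, because $4n<p^2$. For $C=wC_n$, the norm is $np$, the trace is divisible by $p$, and $\alpha$ determines $G$.

An imaginary quadratic order has $\preceq1$ elements of either norm. It remains to note that the sum of $1+\h_j(E)$ over the curves of discriminant $D$ is $\ll\sum\sqrt{|D|}/a\ll_\eps|D|^{1/2+\eps}$, the sum running over reduced forms $(a,b,c)$.

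(b) For $C\neq\Delta$, the Lefschetz formula $C\cdot\Delta=2\psi(C)-2\tr C$ gives $\tr C\preceq n+\sqrt{np}$. The composite $CC'$ contains $\Delta$ with multiplicity $\delta_{C,C'}\psi(C)$. Up to a factor $w$, it is bounded as a cycle by $T_nT_{n'}=\sum_{e|(n,n')}eT_{nn'/e^2}$. Summing over its other components gives the result.
\end{proof}

\section{$j$-height and $\Theta$-height}

\subsection{Admissible metrics}

We use Zhang's admissible pairing \cite{Zh93}. For $P\ne Q$, the number $(P\cdot Q)$ is the weighted sum over all places of $-g_v(P,Q)$. The Green function $g_v$ has a singularity $\log|z|$ and has mean zero for the admissible probability measure $\mu_v$. It is non-positive for $v\nmid p\infty$. If $\omega$ is the canonical sheaf, then
\begin{equation}\label{hodge}
\la P,Q\ra=(P\cdot\infty)+(Q\cdot\infty)-(\infty\cdot\infty)-(P\cdot Q),\qquad(P\cdot P)=-(\omega\cdot P).
\end{equation}
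Let $\overline L$ be an integrable adelic line bundle on $X$ with curvature measures $\rho_v$. Comparing its metrics with admissible ones gives
\begin{equation}\label{potential}
\h_{\overline L}(P)-\h_{\overline L}(\infty)=(\deg L)\big((P-\infty)\cdot\infty\big)-\la L,P\ra+O\Big(\sum_v\sup_x\int|g_v(x,\cdot)|\,d|\rho_v|\Big).
\end{equation}

For $T\in\T_\R$, let $\overline\PP_T$ be the adelic $\R$-line bundle on $X\times X$ with height function $\la Q,TP\ra$, pulled back from the Poincar\'e bundle with its cubist metrics. Let $\overline\Theta_T$ be its restriction to $\Delta$. This has degree $2\tr T$, and it is nef if all $T_f\geq0$. The bundle $\overline\Theta=\overline\Theta_1$ is admissible, of class $\omega+2\infty$. We put $\overline A=\overline\Theta/2g$.

Give $X(\C)$ the hyperbolic metric, except on neighbourhoods of fixed size of the two cusps and of the elliptic points. There we use the Euclidean metric of the usual local parameter. Let $\nu$ be the area form. It has mass $\asymp p$ and is $\ll$ the hyperbolic area form.

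Since $\Gamma_0(p)\subset\mathrm{SL}_2(\Z)$, every point is the centre of an embedded disc $|z|<1$ on which $\nu$ is comparable to Lebesgue measure, uniformly in $p$. We call it the \emph{standard disc}. The mean value inequality for holomorphic forms on these discs gives $\mu_\infty\ll\nu/p$. At a finite place, the standard disc of a point is its residue disc in the minimal regular model over a field of definition.

Estimates of the following kind go back to \cite{MU} and \cite{JK}. We include a proof of the form we need.

\begin{lem}\label{green}
Let $v$ be $p$ or $\infty$. Let $\rho_v$ be the curvature of $j^*\mathcal O(1)$, with the Fubini--Study metric at infinity and the standard metrics elsewhere. Then
$$\sup g_v\ll\frac{\log p}p,\qquad\int|g_v(x,\cdot)|\,d\mu_v\ll\frac{\log p}p,\qquad\int|g_v(x,\cdot)|\,d\rho_v\ll\log p.$$
On the standard disc at $x$, one has $\lim_{z\to0}\big(g_v(x,z)-\log|z|\big)\geq-O(\log p)$.
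\end{lem}

\begin{proof}
The second bound follows from the first, since $g_v$ has mean zero.

Let $v=\infty$. Selberg's bound $\lambda_1\geq3/16$ and the conformal invariance of energy give $\int\phi^2\nu\ll\int|\nabla\phi|^2$ whenever $\phi$ vanishes on half of the $\nu$-mass. Put $u=g_\infty(x,\cdot)$ and let $m$ be a $\nu$-median of $u$.

For $t\geq m$ and $\phi=(u-t)_+$ we have $\int|\nabla\phi|^2=2\pi\int\phi\,\mu_\infty\ll p^{-1}\int\phi\,\nu$. Hence $\Psi(t)=\int(u-t)_+^2\nu$ satisfies $\Psi\ll-\Psi'/p$. Cauchy--Schwarz also gives $\Psi(m)\ll1/p$ and $\int(u-m)_+\nu\ll1$. So $\Psi(t)\le p^{-2}$ for some $t=m+O(\log p/p)$. The mean value inequality on standard discs now yields $\sup u\le m+O(\log p/p)$.

For $\phi=\min((m-u)_+,s)$ we have $\int|\nabla\phi|^2\le2\pi s$. Therefore $\int\phi^2\nu\ll s$. Sobolev's inequality, on a cover by standard discs with bounded overlap, gives $\int\phi^4\nu\ll s^2$. Thus
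$$\nu\{u\le m-s\}\ll\min(p,s^{-1},s^{-2}),$$
and $\int|u-m|\nu\ll\log p$. As $\int u\,\mu_\infty=0$, we get $m\ll\log p/p$. This proves the first bound, and shows that $\int|u|\nu\ll\log p$. The third bound follows because $\rho_\infty\ll\nu$. The last one follows because $u-\log|z|$ is superharmonic on the disc.

Let $v=p$. The reduction graph has two vertices $0$ and $\infty$, joined by $g+1$ edges of length $1$, $2$ or $3$. The measure $\mu_p$ has density at most $1/g$, and $\rho_p=\delta_\infty+p\,\delta_0$. Let $k(x,y)\geq0$ be the potential at $y$ of a unit current from $x$ to the grounded vertex $\infty$. Then $k\le3$. By the maximum principle, $k\le3/(g+1)$ unless $x$ and $y$ are interior to the same edge. So $k_1(x)=\int k(x,\cdot)\,d\mu_p\ll1/p$. The Green function of the graph is
$$\gamma(x,y)=k(x,y)-k_1(x)-k_1(y)+\int k_1\,d\mu_p=k(x,y)+O(1/p).$$
All assertions follow from $g_p=-(i+\gamma)\log p$, where $i\geq0$ is the normalized local intersection number.
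\end{proof}

\subsection{Comparison of heights}

\begin{propo}\label{compare}
For algebraic points $P\ne Q$ of $X$ one has
\begin{align}
|P|^2&=\frac{2g}{p+1}\,\h_j(P)+O\big(|P|\sqrt{\log p}+\log p\big),\label{hj}\\
\la P,Q\ra&\le\frac{\h_j(P)+\h_j(Q)+O(\log p)}{p+1},\label{mumford}\\
(\omega\cdot P)&\le|P|^2+O(1).\label{omega}
\end{align}
In particular $|P|^2+\log p\asymp\h_j(P)+\log p$.
\end{propo}

\begin{proof}
Michel and Ullmo \cite{MU} showed that $g_\infty(0,\infty)\ll\log p/p$, and that the class of $\omega$ satisfies $|\omega|^2\ll\log p$; see also \cite[\S\S3--4]{Pa}. As $0-\infty$ is torsion and $w$ exchanges the cusps, $(\infty\cdot\infty)=(0\cdot\infty)\ll\log p/p$. Apply (\ref{potential}) and Lemma~\ref{green} to $j^*\mathcal O(1)$ and to $\overline\Theta$:
$$\h_j(P)=(p+1)(P\cdot\infty)+O(\log p),\qquad|P|^2=2g\,(P\cdot\infty)-\la\omega,P\ra+O(\log p).$$
This gives (\ref{hj}). The other two bounds follow from (\ref{hodge}) and from $(P\cdot Q)\geq-O(\log p/p)$.
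\end{proof}

\subsection{Hecke translates}

\begin{lem}\label{self}
Let $C\neq\Delta$ be a Hecke curve with $n=n(C)<p$. For every algebraic point $Q$,
$$\la Q,CQ\ra\preceq\sqrt{n/p}\;|Q|^2+(np)^{1/4}(|Q|+1).$$
\end{lem}

\begin{proof}
Put $\tau=\tr(C)/g\preceq\sqrt{n/p}$ and $U=C-\tau$. The bundle $\overline\Theta_U$ has degree $0$ and class $-(C\cap\Delta)-\tau\omega$. Its curvature satisfies $|\rho_v|\le2g\|U\|_\infty\mu_v$, because $\|U\|_\infty\overline\Theta\pm\overline\Theta_U$ are nef. So (\ref{potential}) gives
$$\la Q,CQ\ra=\tau|Q|^2+\la(C\cap\Delta)+\tau\omega,\,Q\ra+O(\|U\|_\infty\log p).$$
We have $\|U\|_\infty\preceq\sqrt n$. Expand $|C\cap\Delta|^2$, using (\ref{hj}) for the diagonal terms and (\ref{mumford}) for the others. Lemma~\ref{fixed} then gives $|C\cap\Delta|^2\preceq\sqrt{np}+(\sqrt{np})^2/p\ll\sqrt{np}$.
\end{proof}

Let $P,Q$ be non-special and $H=\max(|P|^2,|Q|^2,\log p)$. By (\ref{mumford}), there is an absolute constant $c$ such that, for $n(C)<p$, every term of
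$$I_C(P,Q)=\sum_{P'\in CP,\ P'\ne Q}\Big(\frac{cH}p-\la Q,P'\ra\Big)$$
is non-negative. Put $\delta_C=1$ if $Q\in CP$ and $n(C)<p$, and $\delta_C=0$ otherwise. At most one $\delta_C$ is nonzero. For $n(C)<p$ we have
\begin{equation}\label{IC}
\la Q,CP\ra=\delta_C|Q|^2-I_C(P,Q)+O(\psi(C)H/p).
\end{equation}
The functional equation turns the lower bounds $I_C\geq0$ into an upper bound.

\begin{lem}\label{functional}
One has $\displaystyle\sum_{n(C)\le\sqrt p}\frac{I_C(P,Q)}{\sqrt{n(C)}}\ll H\Big(p^{-1/4}+\sum_C\frac{\delta_C}{\sqrt{n(C)}}\Big)$.
\end{lem}

\begin{proof}
Every newform satisfies $(1+w_f)f(i/\sqrt p)=0$. Hence the operator
$$(1+w)\sum_{n<p}e^{-2\pi n/\sqrt p}\,T_n=\sum_{n(C)<p}\theta_C\,C,\qquad\theta_C=\sum_{m\geq1,\ m^2n(C)<p}e^{-2\pi m^2n(C)/\sqrt p},$$
has eigenvalues $O(1)$. We have $\sum\theta_C\psi(C)\ll p$. So (\ref{IC}) gives $\sum\theta_CI_C\ll H(1+\sum\theta_C\delta_C)$. Finally $\theta_C\ll p^{1/4}n(C)^{-1/2}$ for all $C$, and the reverse inequality holds when $n(C)\le\sqrt p$.
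\end{proof}

\section{Curves on the square of $X_0(p)$}

Let $\overline A_1,\overline A_2$ be the two pull-backs of $\overline A$ to $X\times X$. A curve $Z$ on this surface has a bidegree $(a,b)=(A_1\cdot Z,\,A_2\cdot Z)$ and defines an element of $\T_\Q$. One has
$$Z\cdot Z=2ab-2\sum_fZ_f^2,\qquad\PP_T\cdot Z=2\tr(TZ).$$
The next proposition exploits the fact that $Z$ commutes with Hecke correspondences in cohomology, but not as a cycle. Its middle step is a variant of Edixhoven's criterion \cite{Ed} for a curve to be special.

\begin{propo}\label{curves}
Let $Z\subset(X\times X)_\C$ be an irreducible curve of bidegree $(a,b)$ which is not a Hecke curve. Then $\sum_fZ_f^2\ll(\log p)^4\,ab$.
\end{propo}

\begin{proof}
We may assume that $Z$ is not a fibre. The adjunction and Hurwitz formulas give $Z\cdot Z\geq-(2g-2)\min(a,b)$. This suffices if $\max(a,b)\geq g$, so assume $a,b<g$.

A double coset of the Iwahori subgroup at $p$ has degree at least $p$ unless it lies in the normalizer. Hence every modular correspondence of degree less than $p$ is a Hecke curve, and $Z$ is not a modular correspondence.

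Let $\widetilde Z$ be an irreducible component of the inverse image of $Z$ in the square of the upper half-plane. Let $\pi$ and $\Pi$ be its stabilizers in $(\Gamma_0(p)/{\pm1})^2$ and in $\mathrm{PSL}_2(\R)^2$. By the monodromy theorem of Deligne and Andr\'e \cite{An}, $\pi$ is Zariski dense in $\mathrm{PGL}_2^2$. The Lie algebra of $\Pi$ is therefore an ideal, and it is zero because $Z$ is not a fibre. So $\Pi$ is discrete. Since $\pi\backslash\widetilde Z$ has finite area, $[\Pi:\pi]$ is finite.

The first projection $\pi_1$ of $\pi$ has index at most $a$. Suppose that it is intransitive on $\mathbb P^1(\Z/\ell^2)$ for $k$ primes $\ell\ne p$. Then it preserves a nonempty subset of density at most $2^{-k}$ in the product of these lines, on which $\Gamma_0(p)$ is transitive. Hence $2^k\le a$. We can thus fix a prime $\ell\ll(\log p)^2$ at which $\pi_1$ is transitive.

The only point of the Bruhat--Tits tree at $\ell$ fixed by $\pi_1$ is then the base vertex. The group $\Pi\cap\mathrm{PGL}_2^+(\Q)^2$ acts on the tree through its first factor with a finite orbit, so it has a fixed point. Consequently it fixes the base vertex.

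Let $n$ be $\ell$ or $\ell^2$. The effective divisors $(C_n\times1)Z$ and $(1\times C_n)Z$ have no common component. Indeed, such a component would give an element of $\Pi\cap\mathrm{PGL}_2^+(\Q)^2$ whose first coordinate is a primitive matrix of determinant $n$, and this moves the base vertex. The two divisors are numerically equivalent, because $\T_\Q$ is commutative. Their intersection number is non-negative, so
$$\sum_fZ_f^2\,(C_n)_f^2\le\psi(C_n)^2\,ab.$$
Now $C_{\ell^2}=C_\ell^2-\ell-1$. For each $f$, either $(C_\ell)_f^2\geq\ell/2$ or $|(C_{\ell^2})_f|\geq\ell/2$. It follows that $\sum Z_f^2\ll\ell^2ab$.
\end{proof}

\begin{coro}\label{nef}
Let $\|T\|\le1$ and $d_1,d_2>0$ with $d_1d_2=p^{1+\eta}$. If $6\tr(TC)\le d_1\psi(C)$ for every Hecke curve $C$, then $d_1A_1+d_2A_2-3\PP_T$ is nef.
\end{coro}

\begin{proof}
On any other irreducible curve, $\tr(TZ)\ll(\log p)^2\sqrt{g\,ab}$, whereas $d_1a+d_2b\geq2\sqrt{p^{1+\eta}ab}$.
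\end{proof}

Any bounded operator can be brought to this shape by subtracting a small combination of Hecke curves.

\begin{lem}\label{split}
Let $\|U\|_\infty\le1$ and $0<B\le p^{1/2-\eta}$. One can write $U=T+F$, where $F=\sum u_CC$ is supported on $n(C)\le p^\eta B^2$, in such a way that
$$\|T\|\le1,\qquad\sum|u_C|\psi(C)\le B,\qquad\sum u_C^2\psi(C)\ll1,\qquad\overline A\cdot\overline\Theta_{T^2}\ll\log p.$$
One can moreover impose either one of the following conditions, for all Hecke curves $C$:
\begin{enumerate}
\item[(i)] $u_C\geq0$ and $\tr(TC)\le g\psi(C)/B$;
\item[(ii)] $|\tr(TC)|\le g\psi(C)/B$.
\end{enumerate}
\end{lem}

\begin{proof}
Minimize $\frac12\|U-F\|^2+B^{-1}\sum|u_C|\psi(C)$ over families $(u_C)$ with the given support, which are non-negative in case (i). Comparison with $F=0$ gives the first two bounds. Varying a single $u_C$ gives (i) or (ii) when $n(C)\le p^\eta B^2$. For larger $n(C)$ these conditions follow from (\ref{ramanujan}), which gives $\|C\|_\infty\le\psi(C)/B$.

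Put $\sigma^2=\sum u_C^2\psi(C)$. Cutting the sum at $n(C)=B$ shows that $\sum|u_C|\sqrt{n(C)}\ll\sqrt B\,(\sigma+1)$. Lemma~\ref{fixed}(b) then gives
$$\|F\|^2-\sigma^2\preceq B^2/p+(\sigma+1)^2B/\sqrt p.$$
Since $\|F\|\le2$, we obtain $\sigma\ll1$.

Let $Q$ be one of the infinitely many non-special points for which $j(Q)$ is a root of unity. Expand separately the positive and the negative part of $F$, using (\ref{hj}) and (\ref{mumford}). This gives $|FQ|^2\ll(\sigma^2+B^2/p)\log p$. Hence $|Q|^2+|TQ|^2\ll\log p$. The nef bundle $\overline N=\overline\Theta+\overline\Theta_{T^2}$ thus has degree at most $4g$ and essential minimum $O(\log p)$. By Zhang's inequality \cite{Zh95}, $2\,\overline\Theta\cdot\overline\Theta_{T^2}\le\overline N^2\ll p\log p$.
\end{proof}

\section{Vojta's inequality with cubist metrics}

\begin{propo}\label{vojta}
There is an absolute constant $c_0$ with the following property. Let $T\in\T_\R$, and let $d_1'\geq d_1\geq d_2\geq d_2'>0$ satisfy $d_1d_2=d_1'd_2'$. Assume that
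$$d_1A_1+d_2A_2-3\PP_T\quad\text{and}\quad d_1'A_1+d_2'A_2+3\PP_T$$
are nef. Let $P,Q$ be algebraic points with $|P|^2,|Q|^2\geq\log p$, and let $0<\delta\le\min(d_1|Q|^2,d_2|P|^2)$. If
$$\la Q,TP\ra\geq\delta+\frac{d_1|Q|^2+d_2|P|^2}{2g}+c_0d_1,$$
then
$$\frac{\delta^3}{|P|^2|Q|^2}\ll d_1'\Big(d_1d_2\,\frac{\log p}p+\overline A\cdot\overline\Theta_{T^2}\Big).$$
\end{propo}

The idea is that the point $(Q,P)$ lowers the arithmetic volume of a Vojta divisor by a definite amount. We compare that loss with the self-intersection number. No lemma of Roth or Dyson type is needed, and hence no gap between $|P|$ and $|Q|$.

We use three results on adelic $\R$-divisors over a projective surface.
\begin{itemize}
\item \emph{Yuan's inequality} \cite{Yu,YZ}. If $\overline N$ and $\overline M$ are nef, then $\vol(\overline N)=\overline N^3$ and $\vol(\overline N-\overline M)\geq\overline N^3-3\overline N^2\overline M$.
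\item \emph{Fujita approximation} \cite{BC,Mo}. If $\overline L$ is big, then $\vol(\overline L)$ is the supremum of $\overline N^3$ over the nef $\overline N\le\overline L$ on birational models.
\item \emph{The concave transform} \cite{BC,Mo}. Let $\Omega$ be the Okounkov body of a big $L$ for a rational flag. Let $\Omega_t$ be the body of the graded series spanned by the sections of $nL$ with norm $\le1$ at finite places and $\le e^{-nt}$ at infinite places. Put $G(x)=\sup\{t:x\in\Omega_t\}$. Then $\vol(\overline L)=6\int_\Omega\max(G,0)$.
\end{itemize}
We write $\overline L+c$ for $\overline L$ with its archimedean norms multiplied by $e^{-c}$.

\begin{lem}\label{volume}
Let $\overline V=d_1\overline A_1+d_2\overline A_2-\overline\PP_T$, with $V$ ample. Then $\vol(\overline V+c)\geq(\overline V+c)^3$ for all large $c$.
\end{lem}

\begin{proof}
The quadratic form $(d_1+t_0)|x|^2/2g+d_2|y|^2/2g-\la x,Ty\ra$ on $J\times J$ is positive for large $t_0$. Fix such a $t_0$, so that $\overline V+t_0\overline A_1$ is nef. Take $c\geq t_0\overline A^2$ so large that $\overline V+c$ is big, and put $\overline L_t=\overline V+t\overline A_1+c$ for $0\le t\le t_0$.

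Let $\overline N\le\overline L_t$ be nef on a birational model, and let $\overline E=\overline L_t-\overline N$. By the projection formula,
$$\overline E\,\overline L_t\,\overline A_1=\overline E\,(\overline V+t_0\overline A_1)\,\overline A_1+\big(c-(t_0-t)\overline A^2\big)(E\cdot A_1)\geq0.$$
Also $\overline E\,\overline N\,\overline A_1\geq0$. Adding the two gives $\overline N^2\overline A_1\le\overline L_t^2\overline A_1$. Yuan's inequality and Fujita approximation therefore yield
$$\vol(\overline L_{t-s})\geq\vol(\overline L_t)-3s\,\overline L_t^2\overline A_1\qquad(0\le s\le t).$$
Summing over finer and finer subdivisions of $[0,t_0]$, we get
$$\vol(\overline L_0)\geq\overline L_{t_0}^3-3\int_0^{t_0}\overline L_t^2\overline A_1\,dt=\overline L_0^3.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{vojta}]
Put $\overline V=d_1\overline A_1+d_2\overline A_2-\overline\PP_T$ and $\overline V'=d_1'\overline A_1+d_2'\overline A_2+\overline\PP_T$. The classes $V'$ and $V-bA_2$, for $0\le b\le d_2/2$, are ample, and this is all we use. By continuity we may take $T$ and the degrees to be rational.

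Work over a field of definition of $P$ and $Q$, with the flag $X\times\{P\}\ni(Q,P)$. Denote by $b$ the order along the curve and by $a$ the order at the point. By ampleness, the body $\Omega$ of $V$ contains the rectangle $0\le a\le d_1$, $0\le b\le d_2/2$. Its area is $V^2/2=d_1d_2-\tr(T^2)$. In particular $\|T\|_\infty\le d_1$.

\smallskip
\emph{A uniform bound for $G$.} Let $s\neq0$ be a section of $nV$ with norms as in the definition of $\Omega_t$. Then $\h_{\overline V}\geq t$ outside the divisor of $s$. Choose roots of unity $\zeta,\zeta'$ such that this divisor misses $j^{-1}(\zeta)\times j^{-1}(\zeta')$. Fibres of $j$ have trivial class, so the height of $\overline\PP_T$ has mean zero on that set. By (\ref{hj}), we get $G\le e$ for some $e$ with $0<e\ll d_1\log p/p$.

\smallskip
\emph{A bound near the origin.} Let $z_1^az_2^b$ be a monomial in the expansion of $s$ at $(Q,P)$ which is minimal for divisibility. Its coefficient is a well-defined nonzero element of the fibre of $V^{\otimes n}\otimes\omega_Q^{\otimes a}\otimes\omega_P^{\otimes b}$. We bound it at each place by Cauchy's inequality on the product of the two standard discs.

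At a finite place, $V$ has a generator of constant norm on this bidisc. Indeed the cubist metrics come, up to constants, from line bundles on the N\'eron model \cite{MB}. At an infinite place the cubist metrics are Gaussian on the universal cover of $J(\C)$. A standard disc lifts there to a set of bounded diameter, because $g\mu_\infty\ll\nu$. So $V$ has a generator whose logarithmic norm is $O(d_1/g+\|T\|_\infty)=O(d_1)$.

The product formula and the last assertion of Lemma~\ref{green} now give
$$nt\le n\,\h_{\overline V}(Q,P)+c_0nd_1+a\big((\omega\cdot Q)+O(\log p)\big)+b\big((\omega\cdot P)+O(\log p)\big)$$
for an absolute constant $c_0$. By (\ref{omega}) and the hypothesis, there is an absolute $c_1\geq1$ such that
$$c_1(a|Q|^2+b|P|^2)\geq n(t+\delta).$$
This inequality passes to all monomials of $s$, and hence to all linear combinations of such sections. Thus $G(a,b)\le-\delta+c_1(a|Q|^2+b|P|^2)$. In particular $G\le-\delta/2$ on the rectangle $a\le\delta/(4c_1|Q|^2)$, $b\le\delta/(4c_1|P|^2)$, which lies in $\Omega$.

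\smallskip
\emph{Conclusion.} The concave transform of $\overline V+c$ is $G+c$, and $(\overline V+c)^3=\overline V^3+3cV^2$. Apply Lemma~\ref{volume}, using both bounds for $\overline V$ and only the first for $\overline V'$. We obtain
\begin{equation}\label{upper}
\overline V^3+\overline V'^3\le O\Big(d_1'd_1d_2\,\frac{\log p}p\Big)-\frac{3\,\delta^3}{16\,c_1^2\,|P|^2|Q|^2}.
\end{equation}
On the left, the terms of odd degree in $\overline\PP_T$ cancel, because $\overline A_i^2\overline\PP_T=0$ and $d_1d_2=d_1'd_2'$. The terms of degree zero are non-negative, as $\overline A$ is nef.

The Deligne pairing \cite{YZ} of $\overline\PP_T$ with itself, along either projection, is $-\overline\Theta_{T^2}$. Indeed both bundles are pulled back from $J$. There they are multiplied by $4$ under $[2]^*$, and they have the same height function by the Faltings--Hriljac theorem. Hence $\overline A_i\overline\PP_T^2=-\overline A\cdot\overline\Theta_{T^2}$. The left side of (\ref{upper}) is therefore at least $-12\,d_1'\,\overline A\cdot\overline\Theta_{T^2}$, and the proposition follows.
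\end{proof}

\section{A repulsion principle, newform by newform}

\begin{theo}\label{repulsion}
Let $P,Q$ be non-special algebraic points of $X_0(p)$, of any degree, with $|P|\geq|Q|$.
\begin{enumerate}
\item[(a)] Assume that $Q\notin CP$ whenever $n(C)<p$. If $p^{-1/2+\eta}\le\kappa\le1$ and $|Q|^2\geq\kappa^{-4}p^{3/4+3\eta}$, then
$$\sum_f|\la P,Q\ra_f|\ll\kappa\,|P|\,|Q|.$$
\item[(b)] Assume that $Q\in C_0P$ for a Hecke curve $C_0$ with $n(C_0)<p$; the case $Q=P$ is allowed. If $|Q|^2\geq p^{3/4+21\eta}$, then
$$\sum_f\Big|\la P,Q\ra_f-\frac{(C_0)_f}{\psi(C_0)}\,\frac{|P|^2}g\Big|\ll p^{-\eta}|P|^2.$$
\end{enumerate}
\end{theo}

\begin{proof}
Let $U_f=\pm1$ be the sign of the term of index $f$. We must bound $\la Q,UP\ra$ from above. Put $R=|P|/|Q|$, and in case (b) put $\kappa=p^{-\eta}$.

Let $\lambda$ be $p^{1/2+\eta}$ or $p^{3/4+\eta}$, subject to $\lambda\le\kappa p$. Our hypotheses imply $\kappa^3|Q|^2\geq p^{2\eta}\lambda$. Write $U=T+F$ as in Lemma~\ref{split}, with $B=6g/(\lambda R)$. We claim that
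\begin{equation}\label{claim}
\la Q,TP\ra\le O(\kappa|P||Q|)
\end{equation}
holds for a decomposition of type (ii), and also for one of type (i) provided $\kappa^3|P||Q|\geq p^{1+2\eta}$.

To see this, take $d_1=\lambda R$ and $d_1d_2=d_1'd_2'=p^{1+\eta}$. Take $d_1'=d_1$ in type (ii) and $d_1'=\max(d_1,p)$ in type (i). Since $|\tr(TC)|\le g\psi(C)$ in any case, Corollary~\ref{nef} gives both nefness assumptions of Proposition~\ref{vojta}. Put $\delta=\kappa|P||Q|$. We have
$$d_1|Q|^2=\lambda|P||Q|,\qquad d_2|P|^2=p^{1+\eta}\lambda^{-1}|P||Q|.$$
Both numbers lie between $\delta$ and $p\delta$, and $d_1\le\delta$. If (\ref{claim}) failed, the proposition would give $\kappa^3|P||Q|\ll d_1'p^\eta\log p$. This contradicts $\kappa^3|P||Q|\geq p^{2\eta}d_1'$, and the claim is proved.

For the remaining part $F$, formula (\ref{IC}) gives
\begin{equation}\label{F}
\la Q,FP\ra=\sum_Cu_C\delta_C|Q|^2-\sum_Cu_CI_C(P,Q)+O(p^{-1/2}|P||Q|),
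\end{equation}
with $u_C\ll n(C)^{-1/2}$. If $\lambda=p^{3/4+\eta}$, only curves with $n(C)\le\sqrt p$ occur.

\smallskip
(a) Here all $\delta_C$ vanish. If $\kappa^3|P||Q|\geq p^{1+2\eta}$, use type (i) with $\lambda=p^{1/2+\eta}$. Then $u_CI_C\geq0$, and the result follows from (\ref{claim}) and (\ref{F}).

Otherwise $1\le R\le\kappa p^{1/4-\eta}$, so we may use type (ii) with $\lambda=p^{3/4+\eta}$. Lemma~\ref{functional} gives $\sum|u_C|I_C\ll p^{-1/4}|P|^2\le\kappa|P||Q|$, which suffices.

\smallskip
(b) By (\ref{hj}), $R=1+O(p^{-1/4})$. Use type (ii) with $\lambda=p^{3/4+\eta}$, and put $n_0=n(C_0)$. It remains to show that
\begin{equation}\label{goal}
\la Q,FP\ra=\frac{\tr(UC_0)}{g\,\psi(C_0)}\,|P|^2+O(p^{-\eta}|P|^2).
\end{equation}
If $n_0\geq p^{3\eta}$, both sides are $O(p^{-\eta}|P|^2)$, by Lemma~\ref{functional} and (\ref{ramanujan}).

Let $n_0<p^{3\eta}$, and let $n=n(C)\le\sqrt p$. The divisor $CP$ is contained in $CC_0Q$. The composite $CC_0$ is a sum of at most $\psi(C_0)^2$ Hecke curves $C'$, counted with multiplicity, each with $n(C')\le nn_0$. The terms defining $I_C$ are non-negative, and the diagonal contributes none of them. So Lemma~\ref{self} gives
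$$I_C(P,Q)\preceq n_0^3\big(\sqrt{n/p}\,|P|^2+(np)^{1/4}|P|\big).$$
By Cauchy--Schwarz,
$$\sum|u_C|I_C\ll\Big(\sum_{n(C)\le\sqrt p}\frac{I_C^2}{n(C)}\Big)^{1/2}\preceq p^{9\eta}\big(p^{-1/4}|P|^2+p^{3/8}|P|\big),$$
which is $O(p^{-\eta}|P|^2)$. Finally $B\asymp p^{1/4-\eta}$. Condition (ii) and Lemma~\ref{fixed}(b) give
$$\frac{\tr(UC_0)}{g\,\psi(C_0)}=u_{C_0}+O(p^{-1/4+\eta}).$$
Now (\ref{goal}) follows from (\ref{F}).
\end{proof}

\section{Height bounds for points of small degree on $X_0(p)$}

Some conjugates of a point may be isogenous to it. For a non-special $P$, let $\mathcal G(P)$ be the set of Hecke curves $C$ such that $CP$ contains a conjugate of $P$, each counted with the number of such conjugates. Put
$$\rho_f(P)=\sum_{C\in\mathcal G(P)}\frac{C_f}{\psi(C)}.$$
We control this sum by moving to the centre of the isogeny trees, as in Elkies \cite{El}.

\begin{lem}\label{centre}
Let $P_0$ be non-special, of degree at most $p$, with $\h_j(P_0)\geq\sqrt p$. There is an isogenous point $P$, with $\Q(P)\subset\Q(P_0)$ and $\h_j(P)\geq\h_j(P_0)/2$, such that:
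\begin{enumerate}
\item[(a)] $\#\{C\in\mathcal G(P):n(C)<p\}\preceq1$;
\item[(b)] $\rho_f(P)\geq p^{-\eta/4}$ for every $f$, except when $w_f=-1$ and $wP$ is conjugate to $P$.
\end{enumerate}
\end{lem}

\begin{proof}
The set $\mathcal O=\bigcup_CCP_0$ is the restricted product of the vertex sets of the trees at all $\ell\ne p$, and of one edge at $p$. The Hecke curve relating two of its points records their distances in the factors. The stabilizer $\Gamma$ of $\mathcal O$ in the Galois group therefore acts by isometries on each factor.

In each tree, the $\Gamma$-orbit of the coordinate of $P_0$ has a centre. It is a vertex or the midpoint of an edge. Take this vertex, or the end of this edge nearer to $P_0$, and keep the coordinate at $p$. This defines a point $P$, which is fixed by the stabilizer of $P_0$. By the isogeny theorem \cite{GR}, the degree of the isogeny is polynomially bounded in $p$ and $\h_j(P_0)$. Hence $\h_j(P)\geq\h_j(P_0)/2$.

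The group $\Gamma$ moves $P$ only by flipping edges. So $\mathcal G(P)$ has no multiplicities, and it is a group of finite sets $S$ of primes under symmetric difference. The curve attached to $S$ has $C_f/\psi(C)=\prod_{\ell\in S}x_\ell$, where $x_p=w_f$ and $x_\ell=(T_\ell)_f/(\ell+1)$ for $\ell\neq p$.

Choose primes $\ell_1,\dots,\ell_r\ne p$ such that restriction to them maps $\mathcal G(P)$ onto $(\Z/2)^r$, with kernel contained in $\{\emptyset,\{p\}\}$. Then $2^r\le p$. The number in (a) is at most $2p^\eps\prod_i(1+\ell_i^{-\eps})$ for every $\eps>0$, and this proves (a).

Take independent random signs $\epsilon_\ell$ with means $x_\ell$. Then $\rho_f(P)$ is $\#\mathcal G(P)$ times the probability that $\prod_{\ell\in S}\epsilon_\ell=1$ for all $S\in\mathcal G(P)$. Outside the excluded case, whatever the other signs are, exactly one choice of the $\epsilon_{\ell_i}$ achieves this. Hence
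$$\rho_f(P)\geq\prod_{i\le r}\Big(1-\frac{2\sqrt{\ell_i}}{\ell_i+1}\Big)\geq e^{-O(\sqrt r)}\geq p^{-\eta/4}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{maind}]
Take $\eta=\min(\eps,1)/100$ and $\kappa=p^{-\eta}/d$. Replace a point as in the theorem by the point $P$ of Lemma~\ref{centre}, of degree $e\le d$. By (\ref{hj}), Theorem~\ref{repulsion} applies to $P$ and each of its conjugates.

Let $D_P\in J(\Q)\otimes\R$ be the sum of the conjugates, so that $|D_P|_f^2=e\sum_\sigma\la P,P^\sigma\ra_f$. Curves with $n(C)\geq p$ have $C_f/\psi(C)\ll\kappa$. Using Lemma~\ref{centre}(a), we find
$$\sum_f\Big|\,|D_P|_f^2-\rho_f(P)\,\frac{e|P|^2}g\Big|\ll p^{-\eta/2}\,e|P|^2.$$
Consequently, among the forms allowed in Lemma~\ref{centre}(b), all but $o(g)$ satisfy
\begin{equation}\label{spread}
|D_P|_f^2\geq\tfrac12\,p^{-\eta/4}\,e|P|^2/g.
\end{equation}
If $wP$ were not conjugate to $P$, this would contradict (\ref{ranks}) for $r=0$. So $w$ acts on the conjugates of $P$, and it acts freely because $P$ is non-special. Thus $e$ is even, and so is the degree of the original point.

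Let $Q$, of degree $e'$, be obtained in the same way from a second point. Suppose that no conjugate of $Q$ is isogenous to $P$. Theorem~\ref{repulsion}(a) gives
$$\sum_f|\la D_P,D_Q\ra_f|\ll ee'\kappa\,|P||Q|\le p^{-\eta}\sqrt{ee'}\,|P||Q|.$$
For $f\in\mathcal F_1$ we have $|\la D_P,D_Q\ra_f|=|D_P|_f|D_Q|_f$. By (\ref{ranks}) and (\ref{spread}), the same sum is therefore $\gg p^{-\eta/4}\sqrt{ee'}\,|P||Q|$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Keep $\eta$ as above, and take $\kappa=p^{-\eta}$. There are finitely many CM invariants of degree at most $2$, so we need only consider non-special points.

Let $P$ have degree at most $2$ and $\h_j(P)>p^{3/4+\eps}$. If $wP$ is not conjugate to $P$, then $\rho_f(P)\geq1-2\sqrt2/3$ for all $f$, by (\ref{ramanujan}). As before, $|D_P|_f\neq0$ for all but $o(g)$ forms, against (\ref{ranks}). So $P$ lifts a point of $X_0^+(p)(\Q)$. When $w_f=1$, its $f$-component is half that of $D_P$.

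Suppose that $Q\notin\{P,wP\}$ is another such point. Theorem~\ref{repulsion}(b), applied to $(P,P)$ and to $(Q,Q)$, gives
$$\sum_{f\in\mathcal F_1}|\la P,Q\ra_f|=\sum_{f\in\mathcal F_1}|P|_f|Q|_f=\Big(\frac{\#\mathcal F_1}g+o(1)\Big)|P||Q|.$$
Now apply the theorem to the pair $(P,Q)$, and note that $n(C_0)>1$ if case (b) occurs. By (\ref{ramanujan}), the left side is at most $\big(\frac{2\sqrt2}3\cdot\frac{\#\mathcal F_1}g+o(1)\big)|P||Q|$. This contradicts $\#\mathcal F_1\gg g$.

Finally, a non-special point of degree at most $2$ on $X_0(p^2)$ has two images on $X_0(p)$. By \cite[Lemma~7.4]{Pa}, one of them is not exchanged with its conjugate by $w$. Its $j$-height differs from that of the given point by $O(\log p)$. We conclude by applying the above with $\eps/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{integral}]
Let $P$ have degree at most $d$, and suppose that $j(P)$ has a pole at a finite place of $\Q(P)$. By Tate's uniformization, the valuations of $j(P)$ and $j(wP)$ there have ratio $p^{\pm1}$. One of them is therefore at most $-p$, and
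$$\h_j(P)\geq\frac{p\log2}d-O(\log p).$$
For $d\le p^{1/21}$ this exceeds $d^4p^{3/4+1/100}$. Theorems~\ref{main} and~\ref{maind} now apply.
\end{proof}

\end{document}
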